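# Scattering by Lipschitz obstacles in three dimensions: failure of the exponential bound in the wavenumber

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a smooth sound-soft obstacle, Burq's theorem bounds the cut-off resolvent by $Ce^{\alpha k}$, where $k$ is the wavenumber. Chandler-Wilde and Sadeghi deduced the same bound for the inverse of the first kind integral operator $A_k$. They also showed that no bound holds for general compact obstacles. We settle the intermediate case of Lipschitz obstacles in $\mathbb R^3$, showing that: (i) for every $p$ there is a Lipschitz obstacle for which both norms exceed $\exp(k^p)$ along a sequence $k\to\infty$; (ii) for every Lipschitz obstacle both are at most $\exp(k^P)$, for some $P$. As a corollary, there is a bounded Lipschitz domain in $\mathbb R^3$ on which the Lebeau–Robbiano spectral inequality and null controllability of the heat equation both fail.

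## 1. Introduction

We study how fast the solution operators of sound-soft scattering can grow with the wavenumber when the obstacle is Lipschitz. Let $O\subset\mathbb R^3$ be compact, with $\Omega:=\mathbb R^3\setminus O$ connected. For $k>0$ and $f\in L^2_{\rm comp}(\Omega)$, let $v=\mathcal R(k)f\in H_0^{1,\rm loc}(\Omega)$ be the solution of $\Delta v+k^2v=-f$ that satisfies the Sommerfeld radiation condition. If $O\subset B_R:=\{|x|<R\}$, put $\Omega_R:=\Omega\cap B_R$. The norm of the cut-off resolvent is
$$C_{k,R}(\Omega):=\|\mathcal R(k)\|_{L^2(\Omega_R)\to L^2(\Omega_R)}.$$

Caetano et al. [4] reformulated the scattering problem as a first kind integral equation $A_k\phi=g$, which can be posed on $O$ itself. Here $A_k$ maps $H^{-1}_O:=\{\phi\in H^{-1}(\mathbb R^3):\operatorname{supp}\phi\subset O\}$ to its dual, and is given by
$$\langle A_k\phi,\psi\rangle=\langle\mathcal A_k\phi,\psi\rangle,\qquad \mathcal A_k\phi:=\frac{e^{ik|\cdot|}}{4\pi|\cdot|}*\phi .$$
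It is invertible for all $k>0$. Let $\|\cdot\|_k$ be the operator norm obtained from the Sobolev weight $k^2+|\xi|^2$. Chandler-Wilde and Sadeghi [6, Theorem 2.3 and the proof of Proposition 2.7] showed that
$$\|A_k^{-1}\|_k\le Ck^2C_{k,R}(\Omega),\qquad C_{k,R}(\Omega)\le C(1+\|A_k^{-1}\|_k),\qquad k\ge1. \tag{1.1}$$

The worst possible growth of these norms is known at the two ends of the regularity scale. If $O$ is smooth, then Burq [3] proved that
$$C_{k,R}(\Omega)\le Ce^{\alpha k},\qquad k\ge 1, \tag{1.2}$$
however strongly $O$ traps rays. If $O$ is merely compact, the growth can be arbitrarily fast [6, 19]. Lipschitz obstacles, the standard setting for boundary integral equations, lie between these cases. For them a polynomial bound is known outside a set of wavenumbers of small measure [12], but this says nothing about the worst wavenumbers.

We show that (1.2) is false for Lipschitz obstacles in $\mathbb R^3$, and we determine what replaces it.

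The results are stated and discussed in §2. Section 3 contains two preliminary estimates. In §4 we construct exact surface waves on a staircase, and in §5 we join them into an approximate solution in a thin wedge. In §6 we remove the error by perturbing the boundary. The proofs are completed in §7.

## 2. The main results and their significance

### 2.1. The main results

By a *Lipschitz obstacle* we mean the closure $O$ of a bounded open set whose boundary is locally a Lipschitz graph, in the sense of [15, Definition 3.28], such that $\Omega$ is connected.

**Theorem 2.1.** *For every $p\ge1$ there exist a Lipschitz obstacle $O\subset\mathbb R^3$, a circle $\mathcal C\subset\partial O$, wavenumbers $k_\nu\to\infty$, and functions $u_\nu\in H^1_0(\Omega)$ such that*
$$\|u_\nu\|_{L^2(\Omega)}=1,\qquad \|(\Delta+k_\nu^2)u_\nu\|_{L^2(\Omega)}\le\exp(-k_\nu^p),$$
*and every neighbourhood of $\mathcal C$ contains $\operatorname{supp}u_\nu$ for all large $\nu$.*

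A function of bounded support satisfies the radiation condition. Applying the theorem with $p+1$ in place of $p$, and using (1.1), we obtain the following.

**Corollary 2.2.** *For every $p\geq 1$ there exist a Lipschitz obstacle $O\subset\mathbb R^3$ and $k_\nu\to\infty$ such that, whenever $O\subset B_R$,*
$$C_{k_\nu,R}(\Omega)\ge\exp(k_\nu^p)\quad\text{and}\quad\|A_{k_\nu}^{-1}\|_{k_\nu}\ge\exp(k_\nu^p)$$
*for all large $\nu$.*

No faster type of growth is possible.

**Proposition 2.3.** *For every Lipschitz obstacle $O\subset B_R\subset\mathbb R^3$ there exists $P>0$ such that*
$$C_{k,R}(\Omega)\le\exp(k^P)\quad\text{and}\quad\|A_k^{-1}\|_k\le\exp(k^P),\qquad k\ge2.$$

The proofs of Theorem 2.1 and Proposition 2.3 are deferred to §7.

### 2.2. Significance and relation to earlier work

**Remark 2.4 (The trapping mechanism).** General compact obstacles can have cavities with arbitrarily narrow openings. The cone condition rules this out for Lipschitz obstacles. Moreover, their boundaries are locally graphs, for which Rellich identities of the kind used in [5] have a favourable sign. A different mechanism is therefore needed.

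We start from a whispering gallery mode at the bottom of a thin circular groove. The walls carry fine sawtooth corrugations that spiral slightly around the axis. These support surface waves which decay up the groove at a rate we can prescribe. The solution is handed from one wall to the other about $\log k$ times, and its decay rate increases geometrically. The boundary remains a Lipschitz graph in the direction of the spiral.

**Remark 2.5 (Sources of the ideas).** Accelerating decay by passing from one mode to another goes back to Pliś [18] and Meshkov [16], who adjust the coefficients of the equation. Here the equation is fixed and only the boundary can be adjusted. Exact plane wave solutions on right-angled gratings are classical in optics [14]. Solvability by duality from Carleman estimates is standard [10]. Proposition 2.3 combines familiar arguments for continuation from the far field [11] and along chains of balls [1]. The main contribution is Theorem 2.1.

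**Remark 2.6 (Limitations).** The Lipschitz constant of our obstacle is large and depends on $p$. The construction needs the third dimension, and we do not decide whether (1.2) holds for planar Lipschitz obstacles.

### 2.3. Implications for the heat equation

Let $D$ be a bounded domain and $U\subset D$ a non-empty open set. The spectral inequality of Lebeau and Robbiano states that
$$\|\psi\|_{L^2(D)}\le Ce^{C\Lambda}\|\psi\|_{L^2(U)} \tag{2.1}$$
for all combinations $\psi$ of Dirichlet eigenfunctions with eigenvalues at most $\Lambda^2$. It implies that the heat equation is null controllable from $U$. These properties hold for smooth $D$, by the method of [13], and for Lipschitz domains that are locally star-shaped [2]. For general Lipschitz domains (2.1) is taken as a hypothesis in [2, 7].

**Corollary 2.7.** *There exist a bounded Lipschitz domain $D\subset\mathbb R^3$ and a circle $\mathcal C\subset\partial D$ with the following property. If $\overline U\cap\mathcal C=\emptyset$, then (2.1) fails, and the Dirichlet heat equation in $D$ is not null controllable in any time $t_*>0$ by controls in $L^2((0,t_*)\times U)$.*

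*Proof.* Take $p=3$ in Theorem 2.1 and $D=\Omega_R$. For large $\nu$ we have $u_\nu=0$ in $U$. The spectral projection of $u_\nu$ onto $[0,4k_\nu^2]$ differs from $u_\nu$ by at most $\exp(-k_\nu^3)$ in norm. This contradicts (2.1).

By duality, null controllability is equivalent to the inequality
$$\|e^{t_*\Delta}u\|_{L^2(D)}^2\le C\int_0^{t_*}\|e^{t\Delta}u\|^2_{L^2(U)}\,dt,\qquad u\in L^2(D).$$
Duhamel's formula gives $\|e^{t\Delta}u_\nu-e^{-tk_\nu^2}u_\nu\|_{L^2(D)}\le t\exp(-k_\nu^3)$. So the inequality fails for $u=u_\nu$ with $\nu$ large. ∎

## 3. Notation and two preliminary estimates

We write $\mathcal L:=\Delta+k^2$, and $\|\cdot\|$ for the $L^2$ norm. For a bounded Lipschitz domain $D$, let $\mathcal D(D)$ be the space of real $\phi\in H_0^1(D)$ with $\Delta\phi\in L^2(D)$. Its elements are extended by zero, but $\mathcal L\phi$ is always computed in $D$. The Hessian of a function $\Psi$ is denoted $\Psi''$.

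**Lemma 3.1.** *Let $\phi\in\mathcal D(D)$ and let $\Psi$ be real and smooth near $\operatorname{supp}\phi$. Suppose that $\mathbf n\cdot\nabla\Psi\ge0$ a.e. on $\partial D\cap\operatorname{supp}\phi$, where $\mathbf n$ is the inward normal. Put*
$$v:=e^\Psi\phi,\qquad S_+v:=\Delta v+(k^2+|\nabla\Psi|^2)v,\qquad S_-v:=2\nabla\Psi\cdot\nabla v+v\Delta\Psi.$$
*Then*
$$\|e^\Psi\mathcal L\phi\|^2\ge\|S_+v\|^2+\|S_-v\|^2+\int\Big(4\Psi''(\nabla v,\nabla v)+\big(4\Psi''(\nabla\Psi,\nabla\Psi)-\Delta^2\Psi\big)v^2\Big). \tag{3.1}$$
*Also, for every smooth $\mu$,*
$$\int\mu|\nabla v|^2=\int\big(\mu(k^2+|\nabla\Psi|^2)+\tfrac12\Delta\mu\big)v^2-\int\mu vS_+v. \tag{3.2}$$

*Proof.* We have $e^\Psi\mathcal L\phi=S_+v-S_-v$. By Rellich's identity, $-2\int S_+v\,S_-v$ equals the integral in (3.1) plus $2\int_{\partial D}(\mathbf n\cdot\nabla\Psi)|\partial_{\mathbf n}v|^2$. The identity is valid on $\mathcal D(D)$ because $\partial_{\mathbf n}v\in L^2(\partial D)$ [15, Theorem 4.24], so that the density result of [8] applies. Equation (3.2) is Green's formula. ∎

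**Lemma 3.2.** *Given $\Lambda_0>0$ and $0<r_0<1<R_0$, there is $R_1>R_0$ such that, for each $\varepsilon>0$, the following holds with some $C_\varepsilon$. Let $D$ be a rotated epigraph with Lipschitz constant at most $\Lambda_0$, whose boundary meets $\overline{B_{r_0/2}}$. Let $0\le k\le2$, and let $\phi\in H^1(B_{R_1})$ vanish outside $D$. Then*
$$\|\phi\|_{H^1(B_{R_0})}\le\varepsilon\|\phi\|_{L^2(B_{R_1})}+C_\varepsilon\|\mathcal L\phi\|_{L^2(D\cap B_{R_1})}+C_\varepsilon\sup_g\Big|\int\phi\,\mathcal Lg\Big|,$$
*where $g$ ranges over the unit ball of $H^3_0(B_{r_0})$.*

*Proof.* Choose $R_1>2R_0$ so that, for every such $D$, any two points of $D\cap B_{2R_0}$ can be joined in $D\cap B_{R_1}$. Suppose the estimate fails for some $\varepsilon$. Then there are $D_n,k_n,\phi_n$ with $\|\phi_n\|_{H^1(B_{R_0})}=1$ and $\|\phi_n\|_{L^2(B_{R_1})}\le1/\varepsilon$, for which the two quantities multiplying $C_\varepsilon$ tend to zero.

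By Caccioppoli's inequality and compactness, we may assume that $k_n$ converges, that the graphs converge locally uniformly, and that $\phi_n\to\phi$ in $L^2_{\rm loc}(B_{R_1})$. The limit $\phi$ vanishes outside the limiting epigraph $D$. It solves the Helmholtz equation both in $D\cap B_{R_1}$ and in the whole of $B_{r_0}$. By analyticity it vanishes in $B_{r_0}$, and then in $B_{2R_0}$. Caccioppoli's inequality now gives $\|\phi_n\|_{H^1(B_{R_0})}\to0$, a contradiction. ∎

## 4. Surface waves on a staircase

Fix $M:=10^4$. In the next lemma, $e^{-b\tau}\mathfrak v$ solves the planar Helmholtz equation with wavenumber $\kappa$ and vanishes on a periodic graph. For $b>0$ it decays away from that graph.

**Lemma 4.1.** *There exist $\ell>0$, a finite set $\mathcal N\subset(2\pi/\ell)\mathbb Z$, a closed square $\Pi$ centred at $(1,0)$, and complex-valued analytic functions $c_\alpha,\gamma_\alpha$ of $(\kappa,b)\in\Pi$, for $\alpha\in\mathcal N$, with the following properties.*

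1. *We have $\gamma_\alpha^2=(\alpha+ib)^2-\kappa^2$. For each $\alpha$, either $\operatorname{Re}\gamma_\alpha\ge1$ on $\Pi$, or $M/2\le\alpha/\operatorname{Im}\gamma_\alpha\le3M$ on $\Pi$.*
2. *The function*
$$\mathfrak v(\tau,Y;\kappa,b):=\sum_{\alpha\in\mathcal N}c_\alpha e^{i\alpha\tau-\gamma_\alpha Y}$$
*is real and vanishes on a graph $Y=\mathfrak h(\tau;\kappa,b)$. Here $\mathfrak h\ge1$ is $\ell$-periodic in $\tau$ and Lipschitz in $(\tau,\kappa,b)$, and $-3/(2M)\le\partial_\tau\mathfrak h\le3M/2$.*
3. *For some $\tau_0$, we have $\partial_Y\mathfrak v\ne0$ at $(\tau_0,\mathfrak h(\tau_0;\kappa,b))$ for all $(\kappa,b)\in\Pi$.*

*Proof.* We begin with $(\kappa,b)=(1,0)$. Put
$$x_1=\frac{-M\tau+(Y-2)}{\sqrt{1+M^2}},\qquad x_2=\frac{\tau+M(Y-2)}{\sqrt{1+M^2}},\qquad(k_1,k_2)=\frac{(2M,1)}{\sqrt{1+4M^2}}.$$
Let $\mathfrak v_0:=\sin(k_1x_1)\sin(k_2x_2)$ and $\ell:=2\pi\sqrt{1+M^2}/k_2$. Increasing $\tau$ by $\ell$ changes $k_2x_2$ by $2\pi$ and $k_1x_1$ by $-4\pi M^2$. Hence $\mathfrak v_0$ is a sum of four exponentials of the required form. For these, $\alpha/\operatorname{Im}\gamma_\alpha$ equals $(2M^2-1)/(3M)$ or $(2M^2+1)/M$.

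The zero set of $\mathfrak v_0$ is a rectangular grid. It contains the periodic staircase that leaves $(0,2)$ along $x_1=0$, with slope $M$, and descends to $(\ell,2)$ along $k_2x_2=2\pi$, with slope $-1/M$. Let $z_l=(\tau_l,Y_l)$, $1\le l\le n$, be the grid vertices on one period of the staircase, so that the $\tau_l$ are distinct modulo $\ell$. They are non-degenerate saddles of $\mathfrak v_0$. At all other points of the staircase, $\partial_Y\mathfrak v_0\ne0$.

Consider the real and imaginary parts of the evanescent modes $e^{i\alpha\tau-\sqrt{\alpha^2-1}\,Y}$, where $\alpha\in(2\pi/\ell)\mathbb Z$ and $\alpha\ge2$. We claim that their vectors of values at $z_1,\dots,z_n$ span $\mathbb R^n$. Otherwise some $d\ne0$ annihilates all these vectors. Among the indices with $d_l\ne0$, keep those for which $Y_l$ is least. The sum $\sum d_le^{i\alpha\tau_l}$ over these indices then tends to zero as $\alpha\to\infty$. This is impossible, since its mean square over $\alpha$ is $\sum d_l^2>0$.

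Choose $n$ such functions $E_1,\dots,E_n$ with $(E_{l'}(z_l))$ invertible. Continue $\mathfrak v_0$ and the $E_l$ to $(\kappa,b)$ near $(1,0)$ by continuing the square roots $\gamma_\alpha$. They remain real because $\gamma_{-\alpha}=\overline{\gamma_\alpha}$.

For small $e\in\mathbb R^n$, the function $\mathfrak v:=\mathfrak v_0+\sum e_lE_l$ has one saddle near each $z_l$. At the base point, the derivative of the $n$ saddle values with respect to $e$ is $(E_{l'}(z_l))$. The implicit function theorem gives an analytic $e(\kappa,b)$, with $e(1,0)=0$, for which all the saddle values vanish.

Apply the Morse lemma with parameters near the saddles, and the implicit function theorem elsewhere. Each edge of the staircase deforms smoothly into a nodal arc of $\mathfrak v$, and consecutive arcs meet at a saddle. Their union is a periodic graph, locally the maximum or minimum of two smooth functions of $(\tau,\kappa,b)$. All the assertions follow if $\Pi$ is small enough. ∎

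## 5. An approximate solution in a corrugated wedge

### 5.1. Parameters and coordinates

Given $p\ge1$, put $q:=4p$. The other parameters are chosen in the following order.

1. The numbers $\beta\in(0,1/M)$ and $\delta>0$ are small, depending on $q$ and $\Pi$.
2. The angle $\xi>0$ is small, depending on $q,\beta,\delta$. The small angle $\sigma$ is then defined by $\sin\sigma=800\xi/\beta^2$.
3. The integer $m$ tends to infinity.

Constants $C,c$ may depend on the parameters in 1 and 2. They do not depend on $m$, or on the index $j$ and perturbation $g$ introduced below. Constants implied by $O(\xi)$ are also independent of $\xi$. The symbol $o(1)$ refers to $m\to\infty$.

In cylindrical coordinates $(\rho,\varphi,z)$, let $W$ be the wedge of revolution
$$\rho=1-r\sin(\sigma+\theta),\qquad z=r\cos(\sigma+\theta)<\tfrac12,\qquad r>0,\quad 0<\theta<\xi.$$
Its *outer face* is $\theta=0$ and its *inner face* is $\theta=\xi$. We attach the coordinates $(t,y)=r(\cos\theta,\sin\theta)$ to the outer face, and $(t,y)=r(\cos(\xi-\theta),\sin(\xi-\theta))$ to the inner face. In either system, for $n\in\mathbb Z$,
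$$\mathcal L\big(\rho^{-1/2}e^{in\varphi}v(t,y)\big)=\rho^{-1/2}e^{in\varphi}\big(\partial_t^2+\partial_y^2+k^2-(n^2-\tfrac14)\rho^{-2}\big)v. \tag{5.1}$$

### 5.2. The trapped mode

In this subsection we use the coordinates of the outer face. Let $t_0:=m^{-1/2}$. Define $k^2$ to be the lowest Dirichlet eigenvalue of $-\partial_t^2-\partial_y^2+(m^2-\frac14)\rho^{-2}$ in the sector $0<\theta<\xi$, $r<3t_0$. Let $v>0$ be the eigenfunction with maximum $1$. Then
$$U_0:=\rho^{-1/2}v\cos m\varphi$$
solves $\mathcal LU_0=0$. Put
$$a_0:=k\sqrt{2t_0\sin\sigma}=\frac{40k\sqrt{\xi t_0}}{\beta},\qquad T:=a_0t_0,$$
$$E:=k(\xi t_0)^{3/2}=\frac{\beta\xi T}{40},\qquad F(t):=\tfrac23T(t/t_0)^{3/2}.$$

**Lemma 5.1.** *We have $k/m\to1$, so that $T$ and $E$ are comparable to $k^{1/4}$. Moreover,*
$$v+|\nabla v|\le\exp\big(-F(t)-0.93\,ky^{3/2}+o(T)\big),\qquad t_0/2\le r\le2t_0, \tag{5.2}$$
$$\partial_yv(t,0)\ge\exp\big(-F(t)-o(T)\big),\qquad 1/k\le t\le3t_0/2. \tag{5.3}$$

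*Proof.* A test function at scale $m^{-2/3}$ near the vertex shows that $0\le k^2-(m^2-\frac14)\le Cm^{4/3}$. Hence, with $\Delta$ denoting the planar Laplacian in this proof,
$$\Delta v=Qv,\qquad|Q-2k^2d|\le Ck^{4/3},\qquad d:=t\sin\sigma+y\cos\sigma\ge r\sin\sigma.$$

The function $\Theta:=F(t)+0.93ky^{3/2}$ satisfies $\Delta\Theta\ge0$ and $|\nabla\Theta|^2\le2k^2d$. For each $\varepsilon\in(0,1)$ it follows that, where $r\ge C_\varepsilon k^{-2/3}$, we have $Q\geq0$ and $e^{-(1-\varepsilon)\Theta}$ is a supersolution. The maximum principle gives $v\le C'_\varepsilon e^{-(1-\varepsilon)\Theta}$. Gradient estimates at scale $1/k$ then give (5.2).

The maximum of $v$ is attained where $Q\le0$, hence where $r\le Ck^{-2/3}$. After dilation by $k^{2/3}$ the potential is bounded on bounded sets. Boundary Hölder estimates therefore place the maximum at distance at least $ck^{-2/3}$ from the sides. Harnack chains of length $O(\log k)$ and Hopf's lemma give, for any fixed $C_1$,
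$$v\ge k^{-C}y\qquad\text{for }1/k\le t\le C_1k^{-2/3},\quad 0\le y\le\xi t/2.$$

Take $C_1\ge2/\xi$ so large that $Q\ge0$ in the strip $C_1k^{-2/3}<t<2t_0$, $0<y<k^{-2/3}$. In this strip $Q\le F'^2+Ck^{4/3}$ and $F''\le Ck^{4/3}$. So, with $F_*(t):=F(t)+C_2k^{2/3}t$ and $C_2$ large,
$$k^{-C_3}\sin(\pi k^{2/3}y)\big(e^{-F_*(t)}-e^{-F_*(2t_0)}\big)$$
is a subsolution. For $C_3$ large it lies below $v$ on the boundary of the strip, and hence inside. Since $k^{2/3}t_0=o(T)$, this proves (5.3). ∎

### 5.3. Stages and weights

Let $t_j:=t_0e^{j\delta}$, and let $J$ be the largest integer with $t_J\le k^{-1/4}$. The construction has stages $j=0,\dots,J$. Even stages belong to the outer face and odd stages to the inner face. In formulas for stage $j$, the coordinates $(t,y)$ are those of its own face. Put
$$s=s(r):=\delta^{-1}\log(r/t_0),\qquad s_0:=\max(s,0),\qquad s_j:=|s-j|\quad(j\ge1).$$
Stage $j$ occupies the region $s_j\le0.79$.

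For $j\ge1$ the wave of stage $j$ will have amplitude $e^{G_j(t)}$ on its face, where
$$G_j(t):=G(t)-a_jt_j\log^2(t/t_j),\qquad a_j:=\tfrac12a_0(t_j/t_0)^q,\qquad G'(t)=-\tfrac12a_0(t/t_0)^q.$$
The constant of integration is fixed by $G_1(t_{1/2})=-F(t_{1/2})$.

For stage $0$, fix a smooth function $\tilde F$ on $[0,2]$ with $\frac1{10}\le\tilde F'\le2$ and $\tilde F(x)\ge\frac23x^{3/2}$, with equality for $x\ge0.9$. A regularised maximum of $\frac23x^{3/2}$ and $\frac13+\frac x{10}$ will do. Put
$$G_0(t):=-T\tilde F(t/t_0)-E/4.$$

On $[t_{j-1},t_{j+1}]$, or on $[0,t_1]$ if $j=0$, we have
$$a_j/10\le-G_j'\le2a_j,\qquad|G_j^{(l)}|\le C_la_jt_j^{1-l}\quad(l\ge1), \tag{5.4}$$
with $C_l$ independent of $\xi$. For $j\geq1$ we also have $G_j'=-a_j(1+O(q\delta))$.

Define $\omega_j:=2\xi t_j$, which exceeds the width of the wedge in stage $j$. Put $\lambda_0:=8\beta a_0/M$ and $\lambda_j:=\beta a_j$ for $j\ge1$. The weight of stage $j$ is
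$$\Psi_j:=G_j(t)-\lambda_jy+\frac{\lambda_jy^2}{8\omega_j}.$$
The choices of $M$ and $\sigma$ give
$$\lambda_0\omega_0=640E/M<E/10,\qquad\lambda_j^2\ge200k^2\omega_j\quad(j\ge1). \tag{5.5}$$

Each stage is dominated near its ends by its neighbours. Precisely, on $Z_j:=\{0.65\le s_j\le0.79,\ s<J\}$,
$$G_j+E\le\Psi_{j'}-\delta^2T/10, \tag{5.6}$$
where $j'=j\pm1$ is the integer nearest to $s$. To see this when $j,j'\ge1$, note that
$$G_{j'}(r)-G_j(r)\ge\delta^2(0.65^2a_jt_j-0.35^2a_{j'}t_{j'})\ge\delta^2a_jt_j/4,$$
and that $a_jt_j\geq T/2$. When $\{j,j'\}=\{0,1\}$ the same lower bound follows from $(G_1+F)'\ge a_0/4$ on $[t_0,t_1]$. The remaining terms, namely $E$, $\lambda_{j'}y$ and the effect of replacing $r$ by $t$, are $O(\xi)a_jt_j$.

### 5.4. The corrugations and the waves they carry

Let $N_0:=k$. For $j\ge1$, let $N_j$ be the number nearest to $(k^2+a_j^2\cos^2\beta)^{1/2}$ for which $2\pi N_j\cos\beta\in\ell\mathbb Z$. Then $\max(k,a_j)\le2N_j\le k^C$. In stage $j$ we write $Y:=N_jy$. For $j\geq 1$ we also write
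$$\tau:=N_j(t\sin\beta-\varphi\cos\beta),\qquad\kappa(t):=\frac{(k^2+G_j'^2\cos^2\beta)^{1/2}}{N_j},\qquad b(t):=-\frac{G_j'\sin\beta}{N_j}.$$
Since $\beta$ and $q\delta$ are small, $(\kappa(t),b(t))\in\Pi$.

Replace each face by the graph
$$y=H(t,\varphi):=\sum_j\tilde\chi(s(t)-j)\,N_j^{-1}\mathfrak h(\tau;\kappa(t),b(t)).$$
The sum is over the stages $j\ge1$ of that face. The cut-off $0\le\tilde\chi\le1$ equals $1$ on $[-0.8,0.8]$ and is supported in $[-0.9,0.9]$. The choice of $N_j$ makes $H$ $2\pi$-periodic in $\varphi$. Within stage $j\geq1$, the function
$$U_j:=e^{G_j(t)}\,\mathfrak v(\tau,Y;\kappa(t),b(t))$$
vanishes exactly on the corrugated face of that stage.

Let $Y_*:=2+\max\mathfrak h$. Fix a smooth $\vartheta(Y)$ equal to $0$ for $Y\le Y_*$ and to $1$ for $Y\ge Y_*+1$. We call the part of stage $j$ where $Y\le Y_*$ its *layer*.

**Lemma 5.2.** *Given $K>0$, there are real functions $V_j$ on $W\cap\{s_j\le0.79\}$, for $0\le j\le J$, such that for large $m$:*

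1. *$V_j$ vanishes on both corrugated faces. It equals $U_j$ in the layer of stage $j$, and is zero in the layers of stages $j\pm1$.*
2. *$|V_j|+|\nabla V_j|\le e^{G_j+E}$ where $r\ge t_0$.*
3. *$|\mathcal LV_j|\le o(1)N_j^2e^{G_j}\mathbf 1_{\{Y\le Y_*+1\}}+k^{-K}e^{\Psi_j}$.*

*Proof.* **Stage $0$.** Put $V_0:=(1-\zeta)U_0$. The cut-off $\zeta$ equals $1$ at points with $s\ge0.05$ within distance $2Y_*/k$ of the inner face. It is supported at points with $s\ge0$ within distance $3Y_*/k$ of that face, and its first two derivatives are at most $k^C$.

On $\operatorname{supp}\zeta$ we have $y\ge0.99\xi t_0$. So (5.2) and (5.5) give
$$|\mathcal LV_0|\le e^{-F-0.9E}\le e^{\Psi_0-E/2}$$
there, while $\mathcal LV_0=0$ elsewhere. This proves 3. Property 2 follows from (5.2), and 1 is clear.

**Stages $j\ge1$.** Write $N=N_j$. For each $\alpha\in\mathcal N$ we construct a WKB solution $e^\psi\sum_{l\le l_0}(Nt_j)^{-l}\mathsf a_l$ of the planar equation in (5.1), with $n=-\alpha N\cos\beta\in\mathbb Z$. The phase solves
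$$\psi_t^2+\psi_y^2=(n^2-\tfrac14)\rho^{-2}-k^2,\qquad\psi(t,0)=G_j(t)+i\alpha Nt\sin\beta. \tag{5.7}$$
Since $\rho=1+o(1)$, this gives $\psi_y(t,0)^2=N^2(\gamma_\alpha^2+o(1))$, where $\gamma_\alpha$ is evaluated at $(\kappa(t),b(t))$. We take the root $\psi_y(t,0)=-N(\gamma_\alpha+o(1))$. The amplitudes solve the usual transport equations, with $\mathsf a_0=c_\alpha(\kappa(t),b(t))$ and $\mathsf a_l=0$ for $l\ge1$ on $y=0$.

Use the variables $(t,y)/t_j$ and the phase $(\psi-\psi(t_j,0))/(Nt_j)$. The equations are then non-characteristic Cauchy problems with uniformly analytic data. The Cauchy–Kovalevskaya theorem solves them, with uniform bounds on derivatives, for $t_{j-1}\le t\le t_{j+1}$ and $|y|\le c_0t_j$. The number $c_0$ and the bounds are independent of $\xi$, so we may assume $\xi<c_0$. Since $Nt_j\ge ck^{1/2}$, a fixed large $l_0$ makes the error in the equation at most $k^{-K-1}e^{\operatorname{Re}\psi}$.

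We claim that
$$\operatorname{Re}\psi(t,y)\le G_j(t)-2\lambda_jy\qquad\text{for } s_j\le 0.79,\quad 0\le y\le\xi t_j. \tag{5.8}$$
For $0\le y\le \xi t_j$ we have $\nabla\psi(t,y)=\nabla\psi(t,0)+O(\xi)N$. If $\operatorname{Re}\gamma_\alpha\ge1$, then $\operatorname{Re}\psi_y\le-N/2\le-2\lambda_j$, which gives (5.8).

In the other case, the imaginary part of (5.7) shows that $\operatorname{Re}\psi$ is constant along the integral curves of $\nabla\operatorname{Im}\psi$. On these curves
$$\frac{dt}{dy}=-\frac{\alpha\sin\beta}{\operatorname{Im}\gamma_\alpha}+O(\xi)+o(1)\in[-4M\beta,-M\beta/3].$$
Following the curve through $(t,y)$ down to $y=0$ gives $\operatorname{Re}\psi(t,y)\le G_j(t+M\beta y/3)$. With (5.4), this proves (5.8).

Multiply the WKB solutions by $\rho^{-1/2}e^{in\varphi}$, sum over $\alpha$, and take the real part. Multiply the result by a cut-off in $y$ equal to $1$ for $y\le\xi t_j/4$ and to $0$ for $y\ge\xi t_j/2$, and call the product $\tilde U_j$. Since $\lambda_j\xi t_j\ge ck^{1/4}$, (5.8) gives $|\mathcal L\tilde U_j|\le k^{-K}e^{\Psi_j}$.

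For bounded $Y$, Taylor expansion in $y$ shows that $\tilde U_j-U_j$ and its derivatives of order $l\le2$ are $o(1)N^le^{G_j}$. Therefore $V_j:=\vartheta\tilde U_j+(1-\vartheta)U_j$ has the three properties. ∎

Let $\chi_j$ be a smooth cut-off in $s_j$, equal to $1$ for $s_j\le0.7$ and to $0$ for $s_j\ge0.75$. Our approximate solution is
$$V:=\sum_{j=0}^J\chi_jV_j.$$

### 5.5. Perturbations of the faces

On the face of stage $j$, within $s_j\le0.78$, we mark points $x_i$, $i\in I_j$, as follows.

- For $j\ge1$, they are the points with $t\in N_j^{-1}\mathbb Z$ and $\tau\in\tau_0+\ell\mathbb Z$.
- For $j=0$, they are the points with $t\in k^{-1}\mathbb Z$, $t\ge10/(\xi k)$ and $\cos m\varphi=1$.

These points are $c/N_j$-separated. For a fixed large $R_0$, the balls $B(x_i,R_0/N_j)$ cover the points of the wedge, and those within $1/N_j$ of it, that have $Y\le Y_*+1$ and $s_j\le0.75$.

For $i\in I_j$ put $B_i:=B(x_i,r_0/N_j)$ and $\mathfrak m_i:=e^{G_j(x_i)}$. Let $\|g\|_i$ be the $H^3$ norm of $x\mapsto g(x_i+x/N_j)$. Let $I^*$ consist of the indices $i\in I_j$, $0\le j\le J$, with $s_j(x_i)\le0.68$.

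If $r_0$ is small, the balls $3B_i$ are disjoint. Moreover, for $i\in I^*\cap I_j$ there is $\mathfrak m_i'\ge\mathfrak m_i$ such that
$$|\partial_yV|\ge cN_j\mathfrak m_i',\qquad|\nabla^lV|\le CN_j^l\mathfrak m_i'\quad(l\le2)\qquad\text{in }3B_i. \tag{5.9}$$
For $j\ge1$ this follows from Lemma 4.1(3), with $\mathfrak m_i'=\mathfrak m_i$.

For $j=0$, take $\mathfrak m_i'=k^{-1}\partial_yv(x_i)$, which exceeds $\mathfrak m_i$ by (5.3). The boundary Harnack inequality and Hopf's lemma give $v\le C\mathfrak m_i'$ within distance $2/k$ of $x_i$. By analytic boundary regularity [17], applied at scale $1/k$, the function $U_0$ extends across the face as a solution in $3B_i$ and satisfies (5.9). We extend $V$ accordingly.

For a small constant $\varepsilon_1>0$ define
$$\mathcal G:=\Big\{g=\sum_{i\in I^*}g_i:\ g_i\in H_0^3(B_i)\text{ real},\ \|g_i\|_i\le\varepsilon_1\mathfrak m_i\Big\}.$$
This is a compact convex subset of $C^1$. For $g\in\mathcal G$, replace the face inside each $3B_i$, $i\in I^*$, by the surface $\{V=g\}$.

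By (5.9) and the implicit function theorem, the new faces are graphs $y=H_g$ that depend continuously on $g$. They satisfy $N_j|H_g-H|+|\nabla(H_g-H)|\le C\varepsilon_1$. Let $W_g$ be the region between them, with $z<\frac12$. **By construction, $V-g$ vanishes on both faces of $W_g$.**

Put $\partial_\parallel:=\cos\beta\,\partial_t+\sin\beta\,\partial_\varphi$ and $\partial_\perp:=\sin\beta\,\partial_t-\cos\beta\,\partial_\varphi$. Then $\partial_\parallel\tau=0$ and $\partial_\perp\tau=N_j$. The other dependence of $H$ on $t$ contributes $O(1/(N_jt_j))=o(1)$ to its gradient. So we can fix $\varepsilon_1$ such that $N_j|H_g-H|\le r_0/2$ and
$$|\partial_\parallel H_g|\le\xi/8,\qquad-2/M\le\partial_\perp H_g\le2M. \tag{5.10}$$

Let $\mathbf e$ be the vector field, constant in the coordinates $(\rho,z,\varphi)$, that satisfies $\mathbf et=1$, $\mathbf ey=\tan(\xi/2)$ and $\mathbf e\varphi=\tan\beta$ for both faces. Its component in the $(\rho,z)$ plane bisects the wedge. By (5.10), on both faces,
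$$\mathbf e(y-H_g)\ge\xi/4,\qquad|\nabla(y-H_g)|\le3M. \tag{5.11}$$
Both defining functions therefore increase along every direction in a fixed open cone about $\mathbf e$. In particular $W_g$ is Lipschitz, uniformly in $m$ and $g$.

## 6. Removing the error

### 6.1. An estimate for one stage

For $\phi\in\mathcal D(W_g)$ and $i\in I_j$ define
$$[\phi]_i:=N_j^{-1}\|\phi(x_i+\cdot/N_j)\|_{H^1(B_{R_0})},$$
$$\mathrm{obs}_i(\phi):=\sup\Big\{\Big|\int\phi\,\mathcal Lh\Big|:h\in H_0^3(B_i),\ \|h\|_i\le1\Big\}.$$
The normalisation gives
$$N_j^2\int_{B(x_i,R_0/N_j)}|\phi|\le C[\phi]_i. \tag{6.1}$$

**Proposition 6.1.** *There are constants $C_0,C$ such that, for large $m$, every $g\in\mathcal G$, and every $\phi\in\mathcal D(W_g)$ supported in $\{s_j\le0.75\}$,*
$$\mathcal E_j(\phi):=\sum_{i\in I_j}\mathfrak m_i[\phi]_i+k^{-C_0}\big\|e^{\Psi_j}(|\phi|+|\nabla\phi|)\big\|\le k^C\|e^{G_j}\mathcal L\phi\|+C\sum_{i\in I_j}\mathfrak m_i\,\mathrm{obs}_i(\phi).$$

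It is essential that no power of $k$ multiplies the last sum.

*Proof.* We drop the index $j$ from $N_j,a_j,\lambda_j,\omega_j$. Put $\phi_1:=\vartheta(Y)\phi$. Its support meets $\partial W_g$ only on the opposite face. If $(t',y')$ are the coordinates of that face, then $\mathbf n':=\nabla(y'-H_g)$ is an inward normal there. Since $\nabla t'=\nabla t+O(\xi)$ and $\nabla y'=-\nabla y+O(\xi)$, (5.10) gives
$$\mathbf n'\cdot\nabla y=-1+O(\xi),\qquad\mathbf n'\cdot\nabla t\le2\beta/M+O(\xi),\qquad|\mathbf n'|\le3M. \tag{6.2}$$

**Step 1: the interior of the wedge.** We apply Lemma 3.1 to $\phi_1$ with $\Psi=\Psi_j$, so that $v=e^{\Psi_j}\phi_1$. We have $\frac34\lambda\le-\partial_y\Psi\le\lambda$ and $\lambda\ge8\beta a/M$. Hence
$$\mathbf n'\cdot\nabla\Psi\ge\tfrac34\lambda-4\beta a/M-O(\xi)a>0,$$
as the lemma requires.

In the orthonormal frame of the coordinates $(t,y,\varphi)$,
$$\Psi''=\operatorname{diag}\big(G_j'',\ \lambda/(4\omega),\ \rho^{-1}\partial_\rho\Psi\big).$$
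The middle entry contributes at least
$$\frac\lambda\omega\Big(\|\partial_yv\|^2+\frac{9}{16}\lambda^2\|v\|^2\Big) \tag{6.3}$$
to the right side of (3.1). We show that the other terms can be absorbed.

For the first entry, solve the definition of $S_-v$ for $\partial_tv$. By (5.4) and $|\Delta\Psi|\le Ca/t_j=o(a^2)$,
$$|\partial_tv|\le C(a^{-1}|S_-v|+|\partial_yv|+a|v|).$$
So the first entry contributes at most
$$\frac{Ca}{t_j}\big(a^{-2}\|S_-v\|^2+\|\partial_yv\|^2+a^2\|v\|^2\big)$$
in modulus, with $C$ independent of $\xi$. Now $at_j\to\infty$, $\omega=2\xi t_j$, and $\lambda/a$ does not depend on $\xi$. For small $\xi$ this contribution is therefore at most $\|S_-v\|^2$ plus a quarter of (6.3).

The third entry is non-negative if the stage belongs to the outer face, because then $t$ and $y$ both decrease with $\rho$. For the inner face $\partial_\rho\Psi\ge-\lambda$. By (3.2) with $\mu=1$, the negative contribution is then at most
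$$5\lambda\|\nabla v\|^2\le5\lambda(k^2+Ca^2)\|v\|^2+5\lambda\|S_+v\|\|v\|.$$
By (5.5), and since $\omega\to0$, this is at most $\frac12\|S_+v\|^2$ plus a quarter of (6.3).

Finally, $|\Delta^2\Psi|\le Ca/t_j^3=o(\lambda^3/\omega)$. Since $\lambda^3/\omega\to\infty$, we obtain $\|v\|+\|S_+v\|\le C\|e^\Psi\mathcal L\phi_1\|$. Identity (3.2) then bounds $\|\nabla v\|$ with the loss of a power of $k$. Both $\phi-\phi_1$ and $[\mathcal L,\vartheta]\phi$ are supported in $Y\le Y_*+1$. Hence, for some $C_0$,
$$\big\|e^{\Psi_j}(|\phi|+|\nabla\phi|)\big\|\le k^{C_0}\Big(\|e^{G_j}\mathcal L\phi\|+\sum_{i\in I_j}\mathfrak m_i[\phi]_i\Big). \tag{6.4}$$

**Step 2: an estimate without loss near the face.** In this step and the next we dilate space by $N$. The wavenumber becomes $k/N\le2$, and $|\nabla Y|=1$. Fix $i_0\in I_j$ and put
$$\varpi(x):=(1+|x-x_{i_0}|^2)^{-2},\qquad \eta(Y):=-Y-(1+Y)^{1/2}+\frac{Y^2}{8N\omega},$$
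$$\mu:=\eta''=\frac14(1+Y)^{-3/2}+\frac1{4N\omega}.$$
On the support of $\phi_1$ we have $\eta\le0$ and $-\frac32\le\eta'\le-\frac34$. We use the weight $\Psi:=G_j+\Lambda\eta(Y)+\log\varpi$, with $\Lambda$ a large constant.

Apart from $\Lambda\mu\nabla Y\otimes\nabla Y$, its Hessian has three parts:

- a part $O((1+Y)^{-2})$ from $\log\varpi$;
- a part $O(1/(Nt_j))$ from $G_j''$;
- a part $O(\Lambda/N)$ from the curvature of the coordinates.

Since $\Lambda\omega\to0$, for large $m$ we have, with $C$ independent of $\Lambda$,
$$|\Psi''-\Lambda\mu\nabla Y\otimes\nabla Y|\le C\mu,\qquad|\nabla\Psi-\Lambda\eta'\nabla Y|\le C,$$
$$|\Delta^2\Psi|\le C\Lambda\mu,\qquad|\Delta\mu|\le C\mu.$$
By (6.2), the boundary hypothesis of Lemma 3.1 holds for large $\Lambda$. With $v=e^\Psi\phi_1$, (3.1) and (3.2) give
$$\|e^\Psi\mathcal L\phi_1\|^2\ge\|S_+v\|^2+\int\mu\big((\Lambda^3-C\Lambda^2)v^2-C|\nabla v|^2\big),$$
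$$\int\mu|\nabla v|^2\le C\Lambda^2\int\mu v^2+\Lambda^{-2}\|S_+v\|^2.$$
Fixing $\Lambda$ large, we conclude that
$$\int\mu\,e^{2\Psi}\phi_1^2\le\|e^\Psi\mathcal L\phi_1\|^2. \tag{6.5}$$

**Step 3: reduction to the marked balls.** By (5.11), Lemma 3.2 applies about each $x_i$. Let $R_1$ be the radius it provides, and set
$$\Sigma^2:=\sum_{i\in I_j}\varpi(x_i)^2\mathfrak m_i^2\|\phi\|^2_{H^1(B(x_i,R_0))}.$$
The balls $B(x_i,R_1)$ have bounded overlap. On each of them $\mu\ge c$, and $e^\Psi$ is comparable to $\varpi(x_i)\mathfrak m_i$, wherever $Y\ge0$. So (6.5) gives
$$\sum_{i\in I_j}\varpi(x_i)^2\mathfrak m_i^2\|\phi\|^2_{L^2(B(x_i,R_1))}\le C\Sigma^2+C\|e^{G_j}\mathcal L\phi\|^2.$$
Apply Lemma 3.2 to each term of $\Sigma^2$, with $\varepsilon$ small enough to absorb $C\Sigma^2$. Keep only the term $i=i_0$ on the left, and undo the dilation. This gives
$$\mathfrak m_{i_0}[\phi]_{i_0}\le k^C\|e^{G_j}\mathcal L\phi\|+C\sum_{i\in I_j}\frac{\mathfrak m_i\,\mathrm{obs}_i(\phi)}{(1+N^2|x_i-x_{i_0}|^2)^2}.$$
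Now sum over $i_0$. There are at most $k^C$ points, and by their separation the kernel has uniformly bounded sums. Together with (6.4), this proves the proposition. ∎

### 6.2. An exact solution

The domains $W_g$, and hence $C_0$, do not depend on the exponent $K$ in Lemma 5.2. We take $K:=C_0+1$. Put
$$\hat G(x):=\max\{G_j(x):s_j(x)\le0.79\}.$$

**Proposition 6.2.** *For every large $m$ there exist $g\in\mathcal G$ and a non-zero $u\in\mathcal D(W_g)$, supported in $\{r<k^{-1/4}\}$, such that $\|\mathcal Lu\|\le\exp(-k^p)\|u\|$.*

*Proof.* **Step 1: a global estimate.** Let $g\in\mathcal G$, and let $\phi\in\mathcal D(W_g)$ be supported in $\{s<J\}$. Put $\mathcal E(\phi):=\sum_j\mathcal E_j(\chi_j\phi)$. On $Z_j$ we have $\chi_{j'}=1$, so (5.6) gives
$$\sum_j\big\|e^{G_j+E}(|\phi|+|\nabla\phi|)\big\|_{L^2(Z_j)}\le k^Ce^{-\delta^2T/10}\mathcal E(\phi). \tag{6.6}$$
The factor on the right is smaller than any power of $k$.

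Apply Proposition 6.1 to each $\chi_j\phi$. The commutators $[\mathcal L,\chi_j]\phi$, and the terms $\mathrm{obs}_i(\chi_j\phi)$ with $i\notin I^*$, involve $\phi$ only on $Z_j$. They are absorbed using (6.6). Thus, for some $C_1$,
$$\mathcal E(\phi)\le k^{C_1}\|e^{\hat G}\mathcal L\phi\|+C\sum_{i\in I^*}\mathfrak m_i\,\mathrm{obs}_i(\phi). \tag{6.7}$$

Next write $\mathcal LV=\sum_j\chi_j\mathcal LV_j+\sum_j[\mathcal L,\chi_j]V_j$. We estimate the first sum by Lemma 5.2(3) and (6.1), and the second by Lemma 5.2(2) and (6.6). This gives
$$\Big|\int\phi\,\mathcal LV\Big|\le o(1)\,\mathcal E(\phi). \tag{6.8}$$

**Step 2: the linear problem.** The right side of (6.7) is the norm of a linear image of $\phi$ in the $\ell^1$ sum of $L^2(W_g)$ and the duals of the spaces $H^3_0(B_i)$. By (6.8) and the Hahn–Banach theorem, there are therefore $w$ and $g'=\sum_{i\in I^*}g_i'$ such that
$$\|e^{-\hat G}w\|\le k^{C_1},\qquad\|g_i'\|_i\le o(1)\mathfrak m_i,\qquad\int w\,\mathcal L\phi=\int\phi\,\mathcal L(g'-V)$$
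for all $\phi$ as in Step 1. In particular $g'\in\mathcal G$ for large $m$.

Let $\chi\in C_0^\infty(\{r<t_J\})$. Testing with $\chi\phi$ shows that $|\int\chi w\,\Delta\phi|\le C_{m,\chi}\|\phi\|_{H^1}$ for every $\phi\in\mathcal D(W_g)$. Hence $\chi w\in H^1_0(W_g)$. We have found $g'\in\mathcal G$ and $w$ with
$$\begin{gathered}\mathcal L(V-g'+w)=0\ \text{ in }W_g\cap\{r<t_J\},\qquad\|e^{-\hat G}w\|\le k^{C_1},\\ \chi w\in H_0^1(W_g)\ \text{ for all such }\chi.\end{gathered}\tag{6.9}$$

**Step 3: the fixed point.** Fix $m$. Let $\mathcal F(g)$ be the set of $g'\in\mathcal G$ for which (6.9) has a solution $w$. It is non-empty and convex.

The graph of $\mathcal F$ is closed. Indeed, suppose that $g^{(n)}\to g$ and $g'^{(n)}\to g'$ in $C^1$, with corresponding solutions $w_n$. By Caccioppoli's inequality each sequence $(\chi w_n)$ is bounded in $H^1(\mathbb R^3)$. Since the faces converge uniformly, a weak limit $w$ satisfies the equation and the bound in (6.9), and vanishes a.e. outside $W_g$. As $W_g$ is Lipschitz, $\chi w\in H_0^1(W_g)$.

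The Kakutani–Fan theorem [9] states that a set-valued self-map of a compact convex subset of a locally convex space has a fixed point, provided it has a closed graph and non-empty convex values. So there is $g\in\mathcal F(g)$. For this $g$, the function $\tilde u:=V-g+w$ solves $\mathcal L\tilde u=0$ in $W_g\cap\{r<t_J\}$ and vanishes on both faces.

**Step 4: truncation.** Put $u:=\chi\tilde u$, where $\chi$ is a smooth function of $s$ equal to $1$ for $s\le J-0.2$ and to $0$ for $s\ge J-0.1$. On $J-\frac12\le s\le J$,
$$\hat G\le G(t_{J-1})\le-cT(t_J/t_0)^{q+1}\le-ck^{p+1/2}.$$
Lemma 5.2(2), the bounds on $g$ and $w$, and Caccioppoli's inequality for $\tilde u$ then give $\|\mathcal Lu\|\le\exp(-ck^{p+1/2})$.

Near the maximum of the trapped mode we have $V=U_0$, and $U_0$ has $L^2$ norm at least $k^{-C}$ there. In the same region $\hat G\le-E/4$, so $g$ and $w$ have norm at most $k^Ce^{-E/4}$. Hence $\|u\|\ge k^{-C}$, and the proposition follows. ∎

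## 7. Proofs of the main results

### 7.1. The lower bound

*Proof of Theorem 2.1.* For each large $\nu$, apply Proposition 6.2 with some $m=m_\nu$. Dilate the wedge and the function $u$ by the factor $1+2^{-\nu}$, and translate them downwards by $4k^{-1/4}$. Call the results $W_\nu$ and, after normalisation, $u_\nu$. Put $k_\nu:=k/(1+2^{-\nu})$. Then $u_\nu$ is supported in $\{z<0\}$ and satisfies the required inequality in $W_\nu$.

Choose $m_\nu\to\infty$ so fast that $W_\nu\cap\{z\le0\}$ lies within distance $2^{-\nu-3}$ of the circle $\rho=1+2^{-\nu}$, $z=0$. These grooves are disjoint, and they converge to $\mathcal C:=\{\rho=1,\ z=0\}$. Define
$$O:=\{\rho\le3,\ -1\le z\le0\}\setminus\bigcup_{\nu\ge\nu_0}W_\nu.$$
Then $O$ is compact, $\Omega$ is connected, and $u_\nu\in H_0^1(\Omega)$.

It remains to check that $\partial O$ is Lipschitz near the grooves and near $\mathcal C$. Work in the coordinates $(\rho,z,\varphi)$, and prolong each wedge indefinitely upwards. By (5.11), if $\nu_0$ is large, there is a single open cone $\mathcal K$ about $\mathbf e$ such that $W_\nu+\mathcal K\subset W_\nu$ for all $\nu\ge\nu_0$. The half-space $\{z>0\}$ has the same property.

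The union of these sets is therefore open and invariant under translation by $\mathcal K$. So it is the strict epigraph of a Lipschitz function in the direction $\mathbf e$. It coincides with $\Omega$ in the region in question. The change to Cartesian coordinates is a smooth local diffeomorphism, and so preserves this cone property locally, with a smaller cone. Hence $O$ is a Lipschitz obstacle. ∎

### 7.2. The upper bound

*Proof of Proposition 2.3.* By (1.1) it is enough to bound $C_{k,R}(\Omega)$. Let $f\in L^2(\Omega_R)$ have norm $1$, let $v:=\mathcal R(k)f$, and put $\mathcal M:=\|v\|_{L^2(\Omega_{R+3})}$. We may assume that $\mathcal M=e^{2L^2}$, with $L$ at least a large multiple of $k$. We must show that $L\le k^C$. Constants now depend only on $O$ and $R$.

For $r\ge R$, let $\phi_l(r)$ be the projection of $rv(r\,\cdot)$ onto the spherical harmonics of degree $l$. The radiation condition gives
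$$\phi_l(r)=e^{ikr}\sum_{n=0}^l\frac{(l+n)!}{n!\,(l-n)!}\Big(\frac i{2kr}\Big)^n\phi_l^\infty.$$
It follows that $\|\phi_l(r)\|\le e^{l(l+1)/(2kr)}\|\phi_l^\infty\|$. Also $\|\phi_l(r)\|$ is non-increasing in $r$, a standard property of spherical Hankel functions.

Green's formula gives $k\sum_l\|\phi_l^\infty\|^2\le\mathcal M$. So the degrees $l\le L$ contribute at most $C\mathcal M^{3/4}$ to the norm of $v$ on $R+1<r<R+2$. For $l>L$, the radial equation gives $(\|\phi_l\|^2)''\ge cL^2\|\phi_l\|^2$ on $(R,R+3)$. So these degrees contribute at most $Ce^{-cL}\mathcal M$. Using the monotonicity in $r$,
$$\|v\|_{L^2(R+1<|x|<R+3)}\le e^{-cL}\mathcal M. \tag{7.1}$$

Since $|\mathcal A_kf|\le C$, the function $h:=e^{kx_4}(v-\mathcal A_kf)$, which is harmonic in $\Omega_{R+3}\times(-1,1)$, has $L^2$ norm at most $Ce^k\mathcal M$ there. For every ball $B$ with $4B$ in this set,
$$\|h\|^2_{L^2(2B)}\le\|h\|_{L^2(B)}\|h\|_{L^2(4B)}.$$
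Fix $\varepsilon>0$. By connectedness and the cone condition, each point of $\Omega_{R+1}$ at distance at least $\varepsilon/k$ from $O$ is reached from the shell in (7.1) by a chain of at most $C_\varepsilon\log k$ such balls, each contained in the double of its predecessor. Iterating along the chains, and covering by $O(k^3)$ balls, we find that the norm of $v$ on this set of points is at most
$$k^{C_\varepsilon}\exp\big(k-cLk^{-C_\varepsilon}\big)\mathcal M+C.$$

Within distance $\varepsilon/k$ of $O$, the Poincaré and Caccioppoli inequalities bound the norm of $v$ by
$$C\varepsilon k^{-1}\|\nabla v\|_{L^2(\Omega_{R+1})}\le C\varepsilon\mathcal M.$$
Choose $\varepsilon$ small and add the three estimates. This gives $\frac12\le k^C\exp(k-cLk^{-C})$, so $L\le k^{C'}$. ∎

## References

1. G. Alessandrini, L. Rondi, E. Rosset and S. Vessella, The stability for the Cauchy problem for elliptic equations, *Inverse Problems* 25 (2009), 123004.
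2. J. Apraiz, L. Escauriaza, G. Wang and C. Zhang, Observability inequalities and measurable sets, *J. Eur. Math. Soc.* 16 (2014), 2433–2475.
3. N. Burq, Décroissance de l'énergie locale de l'équation des ondes pour le problème extérieur et absence de résonance au voisinage du réel, *Acta Math.* 180 (1998), 1–29.
4. A. M. Caetano, S. N. Chandler-Wilde, X. Claeys, A. Gibbs, D. P. Hewett and A. Moiola, Integral equation methods for acoustic scattering by fractals, *Proc. R. Soc. A* 481 (2025), 20230650.
5. S. N. Chandler-Wilde and P. Monk, Wave-number-explicit bounds in time-harmonic scattering, *SIAM J. Math. Anal.* 39 (2008), 1428–1455.
6. S. N. Chandler-Wilde and S. Sadeghi, Integral equation methods for scattering by general compact obstacles: wavenumber-explicit estimates, arXiv:2601.19456.
7. L. Chen, H. Liu and H. Liu, Boundary spectral inequalities from measurable sets on $W^{2,\infty}$ manifolds and their applications, arXiv:2608.21039.
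8. M. Costabel and M. Dauge, Un résultat de densité pour les équations de Maxwell régularisées dans un domaine lipschitzien, *C. R. Acad. Sci. Paris Sér. I* 327 (1998), 849–854.
9. K. Fan, Fixed-point and minimax theorems in locally convex topological linear spaces, *Proc. Nat. Acad. Sci. USA* 38 (1952), 121–126.
10. L. Hörmander, *Linear Partial Differential Operators*, Springer, 1963, Chapter VIII.
11. V. Isakov, Stability estimates for obstacles in inverse scattering, *J. Comput. Appl. Math.* 42 (1992), 79–88.
12. D. Lafontaine, E. A. Spence and J. Wunsch, For most frequencies, strong trapping has a weak effect in frequency-domain scattering, *Comm. Pure Appl. Math.* 74 (2021), 2025–2063.
13. G. Lebeau and L. Robbiano, Contrôle exact de l'équation de la chaleur, *Comm. Partial Differential Equations* 20 (1995), 335–356.
14. A. Maréchal and G. W. Stroke, Sur l'origine des effets de polarisation et de diffraction dans les réseaux optiques, *C. R. Acad. Sci. Paris* 249 (1959), 2042–2044.
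15. W. McLean, *Strongly Elliptic Systems and Boundary Integral Equations*, Cambridge University Press, 2000.
16. V. Z. Meshkov, On the possible rate of decay at infinity of solutions of second order partial differential equations, *Math. USSR-Sb.* 72 (1992), 343–361.
17. C. B. Morrey and L. Nirenberg, On the analyticity of the solutions of linear elliptic systems of partial differential equations, *Comm. Pure Appl. Math.* 10 (1957), 271–290.
18. A. Pliś, On non-uniqueness in Cauchy problem for an elliptic second order differential equation, *Bull. Acad. Polon. Sci.* 11 (1963), 95–100.
19. S. Sadeghi and S. N. Chandler-Wilde, The cut-off resolvent can grow arbitrarily fast in obstacle scattering, in *Waves 2026 Book of Abstracts*, arXiv:2607.19425.
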